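\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\pt}{\partial_t}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[Nonuniqueness of limits for analytic targets]{Nonuniqueness of limits of harmonic map flow\\ and of tangent maps for analytic targets}
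\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Simon, harmonic map flow from a closed smooth Riemannian manifold into a closed real analytic one has a unique limit, provided it converges smoothly along some sequence of times. The same holds for tangent maps at the vertex of a cone. We show that this proviso cannot be removed in either case. For smooth metrics on $S^3$ arbitrarily close to the round one, we construct a global smooth flow into an analytic target whose weak limits form a circle of harmonic maps, and a harmonic map on the corresponding cone that has all of these as tangent maps.
\end{abstract}

\maketitle

\section{Introduction and results}

Eells and Sampson \cite{ES} introduced the gradient flow of the energy $E(u)=\frac12\int_M|du|^2$ in order to deform a map $u\colon(M,g)\to(N,G)$ between closed manifolds into a harmonic one. For nonpositively curved targets they found a harmonic limit along a sequence of times, and Hartman \cite{Ha} showed that it does not depend on the sequence. Without a curvature assumption the main result on this question is due to Simon \cite{Si}. It applies equally to the two equations
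\begin{equation}\label{eq:main}
\nu\,\nabla_t\pt u-\pt u+\tau(u)=0\quad\text{on }M\times[0,\infty),\qquad\nu\in\{0,1\},
\end{equation}
where $\tau$ is the tension field. For $\nu=0$ this is harmonic map flow. For $\nu=1$ and $\dim M=3$ it says that $v(r,x)=u(x,-2\log r)$ is harmonic for the cone metric $dr^2+\frac14r^2g$, and the limits of $u$ are the tangent maps of $v$ at the vertex. Simon proved that if $(N,G)$ is real analytic, and if $u(\cdot,t_j+\cdot)$ converges \emph{smoothly} to a harmonic map on $M$ for some $t_j\to\infty$, then $u(t)$ converges as $t\to\infty$. The metric $g$ need only be smooth.

The first of these two hypotheses is known to be necessary. Smooth targets with a continuum of limits were constructed by White \cite{Wh} for tangent maps and by Topping \cite{T97} for the flow; see also \cite{T04w}. Kohout, Rupflin and Topping \cite{KRT} found the same picture for Teichm\"uller harmonic map flow: it can wind if the target is smooth, and it converges if the target is analytic and no singularity forms along a suitable sequence of times.

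This leaves the second hypothesis. Does an analytic target still force uniqueness when the limit is approached in a singular way? In the literature on closed domains, the results known to us are all positive. For flows between two-spheres, uniqueness in the presence of bubbles was proved under various assumptions by Topping \cite{T97,T04a} and Waldron \cite{Wa}. For maps from surfaces into general analytic targets, Rupflin \cite{Ru} obtained \L ojasiewicz inequalities near simple bubble trees. Rupflin, Waldron and Woodward \cite{RWW} used related estimates to prove Topping's conjecture on finite-time singularities when the bubbles are isolated. For tangent maps we refer to \cite{CP} and the references there. The oscillating flows $\R^2\to S^2$ of \cite{GNT} are of a different nature, being driven by the initial data at spatial infinity.

We show that in general the answer is no. Let $g_0$ be the round metric of radius $2$ on $S^3\subset\C^2$, and let $\Gamma$ be the great circle $\{z_2=0\}$.

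\begin{thm}\label{thm:flow}
There is a closed real analytic Riemannian manifold $(N,G)$ such that every $C^\infty$ neighbourhood of $g_0$ contains a metric $g$ with the following property. There are smooth harmonic maps $v_\theta\colon(S^3,g)\to(N,G)$, $\theta\in\R/2\pi\Z$, with pairwise disjoint images, and a smooth solution $u\colon S^3\times[0,\infty)\to N$ of harmonic map flow, such that for every $\theta$ there are times $t_j\to\infty$ with
\[
u(t_j)\to v_\theta\quad\text{weakly in }H^1(S^3)\text{ and in }C^\infty_{loc}(S^3\setminus\Gamma).
\]
\end{thm}

The singularity is of the simplest kind: it occurs only at infinite time, and consists of a single bubble along a fixed circle. Taking products with flat tori gives the following.

\begin{cor}
In every dimension $m\geq3$ there is a global smooth harmonic map flow from a closed smooth Riemannian $m$-manifold into a closed analytic one that does not converge in $L^2$.
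\end{cor}

These flows have infinite length in $L^2$. So at their limiting energy level the \L ojasiewicz inequality fails, as does every weaker gradient inequality that would imply finite length.

Our second main result is the elliptic counterpart. The metric $dr^2+\frac14r^2g$ on $\R^4$ is Euclidean when $g=g_0$, so the domain below is an arbitrarily small homogeneous perturbation of Euclidean space.

\begin{thm}\label{thm:cone}
In Theorem \ref{thm:flow} one can also arrange the following. For the metric $dr^2+\frac14r^2g$ on the unit ball $B_1\subset\R^4$ there is a smooth harmonic map $v\colon B_1\setminus\{0\}\to(N,G)$, with $\sup_{r\le1}r^{-2}\int_{B_r}|dv|^2<\infty$, that has every $v_\theta$ as a tangent map. That is, for every $\theta$ there are $r_j\to0$ such that $v(r_jx)\to v_\theta(x/|x|)$ weakly in $H^1(B_1)$ and smoothly away from the plane $\{z_2=0\}$.
\end{thm}

Simon's inequality also implies that a smoothly compact set of harmonic maps into an analytic target has only finitely many energies. A variant of our target shows that without compactness the energies can accumulate from above.

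\begin{thm}\label{thm:spec}
For the same metrics $g$ and a second analytic metric $G'$ on $N$, there is an infinite sequence of smooth harmonic maps $(S^3,g)\to(N,G')$ with strictly decreasing energies.
\end{thm}

\begin{rem}
The construction relies on $g$ being smooth rather than analytic, and the map $v$ is not energy minimising, since its rescalings concentrate energy. We do not settle the uniqueness problem for analytic domain metrics, in particular for tangent maps on Euclidean space, or for minimisers. Nor does the construction apply to surfaces, where every metric is conformal to an analytic one.
\end{rem}

As in the classical example of a non-convergent gradient flow \cite{PM}, and in \cite{Wh,T97,KRT}, our solutions follow a spiral valley of the energy. An analytic target cannot itself contain such a valley. We use a bubble of scale $\la$ to transfer one from the domain. The bubble averages a function $a$, encoded in $g$, against a kernel that depends analytically on an angle $\theta$ in the target. We choose $a$ in the manner of Stieltjes' function with vanishing moments \cite{St}, so that this average is
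\[
F\approx e^{-1/\la}\Big(1+\delta-\cos\big(\theta-\tfrac1{4\la}\big)\Big).
\]
The main difficulty is that an error of any finite order in $\la$ would swamp $F$. We therefore design the target so that the relevant part of the energy is an exact sum of squares, and $F$ is the exact obstruction to their vanishing. The model is the energy identity for holomorphic curves, whose energy does not depend on the choice of compatible almost complex structure \cite{Gr}.

Section \ref{sec:con} contains the construction of the target, the domain and a family of approximate solutions. In Section \ref{sec:dyn} we state a gradient inequality near this family, deduce the three theorems from it, and then prove it.

\section{Construction of the target and the domain}\label{sec:con}

The construction has parameters $\delta\in(0,1)$ and $\eps\in[0,\eps_0]$ in the target, and a small parameter $\eta>0$ in the domain. Constants $c,C,C_0,C_1,\dots$ are positive and independent of all three. The constants implied by $O(\cdot)$ may depend on $\delta$. We always write $\la=e^\si$ and assume that $\la$ is small in terms of $\delta$. A quantity is $O(\la^\infty)$ if it is $O(\la^n)$ for every $n$. A function of $s\in\R$ is \emph{flat} if it and all its derivatives decay faster than every $e^{-n|s|}$.

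Let $Q(s)=2\arctan e^s$ and $Q_\si=Q(\cdot-\si)$. Then $Q'=\sin Q=\sech s$ and $\cos Q=-\tanh s$. We shall often use that
\begin{equation}\label{eq:sech}
\sech s\,\sech(s-\si)\leq4\la,\qquad\la\leq\frac{\sech s}{\sech(s-\si)}\leq\la^{-1}.
\end{equation}

We begin with the function $a$ and the kernel. Let $\gamma=-\log(1-i/4)$, so that $|\Ima\gamma|=\arctan\frac14<\frac\pi{12}$, and put
\begin{gather*}
f(z)=-e^{-2\cosh z}\tanh z,\qquad a(s)=\tfrac6\pi\Rea f\big(s+\tfrac{i\pi}{12}\big),\\
\kappa(s,\theta)=(1+\delta)\sech(6s)-\Rea\big(e^{-i\theta}\sech(6s-6\gamma)\big).
\end{gather*}
The function $a$ is odd and flat. If $h=Q(s)$ then
\[
\sech(6s-6\gamma)=\frac{2\sin^6h}{e^{-6\gamma}(1-\cos h)^6+e^{6\gamma}(1+\cos h)^6},
\]
and the denominator has no zero for $\cos h\in[-1,1]$ because $|12\Ima\gamma|<\pi$. The same holds with $0$ in place of $\gamma$. Hence
\begin{equation}\label{eq:k}
\kappa(s,\theta)=\sin^6Q(s)\;k(\cos Q(s),\theta)
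\end{equation}
for a function $k$ that is analytic on $[-1,1]\times S^1$, with bounds independent of $\delta$.

\begin{lemma}\label{lem:F}
Let $F(\si,\theta)=\int_\R a(s)\kappa(s-\si,\theta)\,ds$ and $\D=\partial_\theta-4\la\partial_\si$. Then
\begin{gather}
F=e^{-1/\la}\Big(1+\delta-\cos\big(\theta-\tfrac1{4\la}\big)+O(\la)\Big),\qquad\la|\partial_\si F|+|\partial_\theta F|=O(F),\label{eq:F}\\
\D F=(-4+O(\la))F.\label{eq:DF}
\end{gather}
\end{lemma}

\begin{proof}
Integrating $f(z)/\sinh(6z-6\si)$ around the strip $|\Ima z|\leq\pi/12$ gives
\[
\int_\R a(s)\sech(6s-6\si)\,ds=f(\si).
\]
By analytic continuation this remains true for complex $\si$ in the open strip. Thus $F=(1+\delta)f(\si)-\Rea(e^{-i\theta}f(\si+\gamma))$. Now
\[
f(\si)=e^{-1/\la}(1+\la r_0(\la)),\qquad f(\si+\gamma)=e^{-1/\la}e^{i/(4\la)}(1+\la r_1(\la))
\]
with $r_0,r_1$ analytic at $0$. The claims follow, since $\D(1/\la)=4$ and $\D(\theta-\frac1{4\la})=0$.
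\end{proof}

On $S^3$ we use the Euler angles
\[
(z_1,z_2)=\big(e^{i(\chi+\vp)/2}\cos\tfrac y2,\ e^{i(\chi-\vp)/2}\sin\tfrac y2\big),
\]
in which $g_0=dy^2+\sin^2y\,d\vp^2+(d\chi+\cos y\,d\vp)^2$ and the Hopf map to $S^2$ is $(y,\vp)$. On the domain we substitute $y=Q(s)$, so that $\Gamma=\{s=-\infty\}$, and consider metrics
\begin{equation}\label{eq:g}
g=\sech^2s\,(ds^2+d\vp^2)+(d\chi+B(s)\,d\vp)^2.
\end{equation}
Such a metric is smooth whenever $(B-\cos Q)\,d\vp$ extends smoothly to $S^2$.

The target is
\[
N=S^3\times S^1\times S^1\times S^2\times S^2\subset\R^{14},
\]
with coordinates $(y,\vp,\chi)$, $\psi$, $\theta$, $x$, $\tilde x$ on the five factors. Define functions and one-forms on $N$ by
\begin{align*}
b&=\cos y+\sin\psi\sin^4y,&\rho&=\eps\sin\psi\sin^2y\,(1+\tilde x_3)\,k(x_3,\theta),\\
\mu&=x_1\tilde x_1+x_2\tilde x_2,&A&=2-\tilde x_3-\rho\,(1-x_3^2)\,x_3\,\mu,\\
\omega&=x_1dx_2-x_2dx_1,&\alpha&=\tilde x_3(x_1d\tilde x_1+x_2d\tilde x_2)-\mu\,d\tilde x_3,
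\end{align*}
and $\tilde\omega=\tilde x_1d\tilde x_2-\tilde x_2d\tilde x_1$. The metric is the quadratic form
\begin{equation}\label{eq:G}
\begin{split}
G={}&dy^2+\sin^2y\,d\vp^2+(d\chi+b\,d\vp)^2+d\psi^2+d\theta^2\\
&+A|dx|^2+|d\tilde x|^2-\omega\tilde\omega+2\rho(1-x_3^2)\,\alpha\,dx_3+\rho^2(1-x_3^2)^3dx_3^2.
\end{split}
\end{equation}
It is analytic, because $\cos y$, $d\chi+\cos y\,d\vp$ and $\sin^2y\,d\vp$ are analytic on $S^3$. For $\eps=0$ it is positive definite, since then $A\geq1$ and $|\omega\tilde\omega|\leq|dx||d\tilde x|$. We fix $\eps_0>0$ so that it is uniformly positive definite for all $\eps\leq\eps_0$ and all $\delta$. The target in Theorems \ref{thm:flow} and \ref{thm:cone} has $\eps=\eps_0$. Smaller values are needed only for a homotopy.

The torus of translations in $(\vp,\chi)$ acts on $S^3$. We let it act on $N$ in the same way on the first factor, and by rotating $x$ and $\tilde x$ through the angle $\vp$ about their third axes. We also have the involution that changes the signs of $\vp,\chi,x_2,\tilde x_2$. All these maps are isometries of $g$ and $G$, and they act linearly on $\R^{14}$. We call a map, or a vector field along a map, \emph{symmetric} if it is equivariant for them.

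A symmetric map sends the curve $\{\vp=\chi=0\}$ into the fixed set of the involution. This set is a totally geodesic five-torus, on which we write
\[
x=(\sin h,0,\cos h),\qquad\tilde x=(\sin w,0,\cos w).
\]
So the map is determined by its \emph{profile} $V(s)=(y,\psi,\theta,h,w)(s)$. Apart from the limits $v_\theta$, all our maps satisfy
\begin{equation}\label{eq:bc}
(y,h,w)(-\infty)=(0,0,0),\qquad(y,h,w)(+\infty)=(\pi,\pi,0).
\end{equation}

\begin{lemma}\label{lem:energy}
A symmetric $C^1$ map satisfying \eqref{eq:bc} has energy
\begin{equation}\label{eq:energy}
\frac E{8\pi^2}=3+J(y,\psi)+\frac12\int_\R\big(\theta'^2+AR_1^2+R_2^2\big)\,ds,
\end{equation}
where
\begin{gather*}
J(y,\psi)=\frac12\int_\R\big(y'^2+\sin^2y+\psi'^2+(b-B)^2\big)\,ds,\\
R_1=h'-\sin h,\qquad R_2=w'+\cos h\sin w-\rho h'\sin^4h.
\end{gather*}
\end{lemma}

\begin{proof}
The fields $\cosh s\,\partial_s$, $\cosh s\,(\partial_\vp-B\partial_\chi)$ and $\partial_\chi$ are orthonormal for $g$, and integrating out the angles leaves the measure $8\pi^2\sech^2s\,ds$. So the first line of \eqref{eq:G} contributes $1+J+\frac12\int\theta'^2$. On the five-torus we have $\alpha=\sin h\,dw$ and $A=2-\cos w-\rho\sin^3h\cos h\sin w$. Hence the second line contributes half the integral of
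\[
A(h'^2+\sin^2h)+(w'-\rho h'\sin^4h)^2+\cos^2h\sin^2w=AR_1^2+R_2^2-2\big((2-\cos w)\cos h\big)'.
\]
By \eqref{eq:bc} the last term has integral $4$.
\end{proof}

We now choose the domain metric so that $J$ has a strictly stable critical point which carries the function $a$ into the coefficient $\rho$.

\begin{lemma}\label{lem:domain}
For small $\eta>0$ there are functions $B,y_0,\psi_0$ with the following properties. The metric \eqref{eq:g} is smooth, and $(y_0,\psi_0)$ is the profile of a smooth map $S^3\to S^3\times S^1$. As $\eta\to0$ these converge smoothly to $g_0$ and $(\mathrm{id},0)$. Moreover
\begin{equation}\label{eq:inject}
\sin\psi_0\sin^2y_0=\eta a,
\end{equation}
and $(y_0,\psi_0)$ is a critical point of $J$ at which
\begin{equation}\label{eq:hess}
d^2J(\xi,\xi)\geq c\int_\R\big(\xi_y'^2+\xi_y^2+\xi_\psi'^2+\xi_\psi^2\sech^2s\big)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
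With $q=b-B$, the Euler--Lagrange equations are
\[
\psi''=q\cos\psi\sin^4y,\qquad y''=\sin y\cos y+q\,\partial_yb.
\]
We look for $y_0=Q(s+\ell(s))$ with $\ell$ odd. Given $\ell$, define a small function $\psi_0$ by \eqref{eq:inject}, define $q$ by the first equation, and put $B=b(y_0,\psi_0)-q$. The second equation becomes
\begin{equation}\label{eq:ell}
\ell''+(2+\ell')\ell'\cos y_0=q\,(4\sin\psi_0\sin^2y_0\cos y_0-1).
\end{equation}
Both sides are odd. As $a$ is flat, the right-hand side has the form $\eta(r_1+r_2\ell'')$, where the $r_i(s,\ell,\ell',\eta)$ and all their partial derivatives are flat in $s$, uniformly for small $(\ell,\ell',\eta)$.

At $(\ell,\eta)=(0,0)$ the linearisation of \eqref{eq:ell} is $\ell\mapsto\cosh^2s\,(\ell'\sech^2s)'$. This is an isomorphism from the odd $C^2$ functions with $(|\ell'|+|\ell''|)\cosh s$ bounded to the odd continuous functions $m$ with $m\cosh s$ bounded. Its inverse is given by $\ell'=\cosh^2s\int_{-\infty}^sm\sech^2$. The implicit function theorem therefore gives a solution of size $O(\eta)$.

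For $s\leq-1$ we have $(2+\ell')\cos y_0>0$, so $|\ell'(s)|$ is at most the integral over $(-\infty,s)$ of the modulus of the right-hand side of \eqref{eq:ell}. Using parity and differentiating the equation, we see that $\ell'$, $\psi_0$ and $q$ are flat, with bounds $O(\eta)$. Thus $\ell$, $\psi_0$ and $q\,d\vp$ extend smoothly to $S^2$ and tend to zero smoothly with $\eta$. The map with profile $y_0$ is the normalisation of $(z_1,e^\ell z_2)$, and
\[
\cos y_0-\cos Q=-\frac{\tanh\ell}{1+\tanh s\tanh\ell}\sech^2s.
\]
This proves the assertions on smoothness and convergence.

For $\eta=0$ the second variation is
\[
\int_\R(\xi_y'-\xi_y\cos Q)^2+\xi_\psi'^2+(\xi_y\sin Q-\xi_\psi\sin^4Q)^2\,ds.
\]
It differs from the integral in \eqref{eq:hess} by a compact form. It vanishes only if $\xi_y=c_1\sin Q$ and $\xi_\psi=c_2$ for real constants with $c_1\sin^2Q\equiv c_2\sin^4Q$, that is, only if $\xi=0$. So it is coercive. The second variation at $(y_0,\psi_0)$ converges to it in norm as $\eta\to0$, which gives \eqref{eq:hess}.
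\end{proof}

From now on $g$ is one of these metrics, and we work with the excess
\[
\E=\frac E{8\pi^2}-3-J(y_0,\psi_0).
\]
We write $\langle\cdot,\cdot\rangle$ and $\norm\cdot$ for the $L^2$ product and norm on $S^3$, with the volume divided by $8\pi^2$. The tension field of a symmetric map is symmetric, and is determined by $d\E(\xi)=-\langle\tau,\xi\rangle$ for symmetric fields $\xi$.

Fix an even smooth function $\beta\geq0$ supported in $[-1,1]$ with $\int\beta=1$. For $p=(\si,\vt)$ put $\Phi=\Phi(p)=\eps\eta F(p)$. Let $u_p$ be the symmetric map with profile $U_p=(y_0,\psi_0,\vt,Q_\si,w_p)$, where
\begin{equation}\label{eq:wp}
\tan\frac{w_p(s)}2=\eps\eta\cosh(s-\si)\int_{-\infty}^s\big(a(s')\kappa(s'-\si,\vt)-F(p)\beta(s'-\si)\big)\,ds'.
\end{equation}
Let $v_\vt$ be the smooth symmetric map with profile $(y_0,\psi_0,\vt,\pi,0)$. The images of the $v_\vt$ are pairwise disjoint.

\begin{lemma}\label{lem:approx}
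The map $u_p$ is smooth, and for every $j$ we have $\norm{u_p}_{C^j}=O(\la^{-j})$ and $\norm{\tau(u_p)}_{C^j}=O(\la^\infty)$. The function $w_p$ and its derivatives in $(s,\si,\vt)$ are $O(\la^2\sech(s-\si))$. The residual $R=(R_1,R_2)$ satisfies
\begin{equation}\label{eq:Rp}
R(U_p)=(0,-\Phi\beta_p),\qquad\beta_p=(1+\cos w_p)\cosh(s-\si)\beta(s-\si).
\end{equation}
As $\si\to-\infty$ we have $u_p\to v_\vt$ in $C^\infty_{loc}(S^3\setminus\Gamma)$, uniformly in $\vt$. In particular $v_\vt$ is harmonic.
\end{lemma}

\begin{proof}
The integrand in \eqref{eq:wp} has total integral zero, so we may integrate from either end. Since $a$ is flat and $F=O(\la^\infty)$, the integrand and its derivatives are $O(\la^2\sech^4(s-\si))$ by \eqref{eq:sech}. This gives the bound on $w_p$. The integrand is also flat, uniformly in $p$. So $e^{i\vp}\tan(w_p/2)$ is smooth on $S^2$ with $C^j$ norms $O(\la^{-1})$, and the bounds on $u_p$ follow. On a half-line $s\geq s_1$ the kernel and its derivatives are $O(\la^6)$, and eventually $\beta(s-\si)=0$. This gives the convergence to $v_\vt$.

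Along $U_p$ we have $h'=\sin h$. By \eqref{eq:k} and \eqref{eq:inject},
\[
R_2=\frac{1+\cos w}{\sin h}\Big(\big(\sin h\tan\tfrac w2\big)'-\eps\eta\,a(s)\kappa(s-\si,\vt)\Big),
\]
which is \eqref{eq:Rp}. By \eqref{eq:energy} the first variation of $\E$ at $U_p$ is therefore $\xi\mapsto-\Phi\int\beta_p\,DR_2(U_p)\xi$. So $\tau(u_p)$ is supported in $|s-\si|\leq1$, and its $C^j$ norms are at most $\Phi$ times a power of $\la^{-1}$.
\end{proof}

\section{A gradient inequality and nonconvergence}\label{sec:dyn}

Fix $p_0=(\si_0,\vt_0)$, with $\la_0=e^{\si_0}$ small in terms of $\delta$ and with $\vt_0=1/(4\la_0)$. We call a symmetric $C^1$ map $v$ with profile $V$ \emph{adapted}, with parameter $p=(\si,\vt)$, if
\begin{equation}\label{eq:adapted}
\si<\si_0+1,\qquad\norm{v-u_p}_{C^1(S^3,\R^{14})}<\la^3,
\end{equation}
and if the small difference $\xi=V-U_p$ satisfies
\begin{equation}\label{eq:orth}
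\int\beta(s-\si)\xi_h\,ds=0,\qquad\int\beta(s)\xi_\theta\,ds=0.
\end{equation}
The conditions \eqref{eq:orth} say that $\int\beta(s-\si)h\,ds=\pi/2$ and $\int\beta\theta\,ds=\vt$. The function $\si'\mapsto\int\beta(s-\si')h\,ds$ is $C^1$ close to the increasing function obtained by putting $Q_\si$ in place of $h$. So it takes the value $\pi/2$ only at $\si$, with derivative at least $c$. It follows that $p$ is unique (with $\vt$ taken modulo $2\pi$), that it depends smoothly on $v$, and that being adapted is an open condition. Along a path of adapted maps $u(t)$ we also get
\begin{equation}\label{eq:pdot}
|p'|\leq C\norm{\pt u}_{C^0},\qquad|p'|\leq C\la^{-1}\norm{\pt u}.
\end{equation}
We regard $\xi$ as a symmetric vector field along $v$, and measure it by
\[
\norm\xi_*^2=\int_\R|\xi'|^2+\xi_y^2+\xi_h^2+\xi_w^2+(\xi_\psi^2+\xi_\theta^2)\sech^2s\,ds.
\]
Note that $\norm\xi\leq C\norm\xi_*$. The next proposition contains all that we need to know about the energy. It is essential that $c$ and $C$ do not depend on $\delta$.

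\begin{prop}\label{prop:key}
Every adapted map satisfies
\begin{gather}
c\,(\norm\xi_*^2+\Phi^2)\leq\E\leq C(\norm\xi_*^2+\Phi^2),\label{eq:coerc}\\
d\E(\xi)\geq\E-C\Phi^2.\label{eq:grad}
\end{gather}
If $\eps>0$ then no adapted map is harmonic.
\end{prop}

We postpone its proof to the end of the paper. Its first consequence is that a solution of \eqref{eq:main} which is polynomially close to the family $u_p$ is in fact much closer, and cannot climb the ridges of $F$.

\begin{lemma}\label{lem:apriori}
Let $u$ be a smooth symmetric solution of \eqref{eq:main} on $S^3\times[0,T]$ with $u(0)=u_{p_0}$. If $\nu=1$, assume also that $T\geq1$ and $\pt u(T)=0$. Suppose that for every $t$
\begin{equation}\label{eq:trap}
u(t)\text{ is adapted, with parameter }p(t),\quad\text{and}\quad\norm{\pt u(t)}_{C^0}<\la(t)^3.
\end{equation}
Then, with constants independent of $T$, for all $t'\leq t$ and all $j$,
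\begin{gather}
F(p(t))\leq C_0F(p(t')),\qquad\si(t)\leq\si(t')+\tfrac12,\qquad\int_0^T\norm{\pt u}^2dt\leq\E(u_{p_0}),\label{eq:mono}\\
\norm{u(t)-u_{p(t)}}_{C^j}+\norm{\pt u(t)}_{C^j}=O(\la(t)^\infty).\label{eq:close}
\end{gather}
\end{lemma}

\begin{proof}
Let $H=\E(u(t))-\frac\nu2\norm{\pt u}^2$. By \eqref{eq:main} we have $H'=-\norm{\pt u}^2$. Also $H\leq\E$, and $H(T)=\E(u(T))\geq0$. This gives the last inequality in \eqref{eq:mono}. If $\eps=0$ then $\E(u_{p_0})=0$, so $u\equiv u_{p_0}$ and we are done. Assume that $\eps>0$.

By \eqref{eq:F}, \eqref{eq:pdot} and \eqref{eq:trap}, both $\la$ and $\Phi$ change only by a factor $1+O(\la^2)$ on time intervals of length one. We claim that
\begin{equation}\label{eq:H}
c\,\Phi^2\leq H\leq C\Phi^2\quad\text{on }[0,T].
\end{equation}
For $\nu=0$ the lower bound follows from \eqref{eq:coerc}. For $\nu=1$ we have $H'=2(H-\E)$, so
\[
H(t)=e^{-2(T-t)}\E(u(T))+2\int_t^Te^{-2(t'-t)}\E(u(t'))\,dt'.
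\]
This is an average of $\E$ that gives weight at least $1-e^{-2}$ to $[t,t+1]$, and \eqref{eq:coerc} applies again.

For the upper bound let $I=\langle\pt u,\xi\rangle$, so that $|I|\leq C\norm{\pt u}\,\E^{1/2}$. Testing \eqref{eq:main} with $\xi$ gives
\[
d\E(\xi)=\nu I'-I-\nu\langle\pt u,\nabla_t\xi\rangle.
\]
As $\xi$ and $\partial_pU_p$ are bounded, \eqref{eq:pdot} gives $\norm{\nabla_t\xi}\leq C\la^{-1}\norm{\pt u}$. Suppose $t+1\leq T$, and let $\zeta(t')=\sin(\pi(t'-t))$. Multiply by $\zeta^2$, integrate over $[t,t+1]$ and use \eqref{eq:grad}. The result is
\[
\int\zeta^2\E\leq C\Phi(t)^2+C\int\zeta\,\E^{1/2}\norm{\pt u}+\frac C{\la(t)}\int\norm{\pt u}^2.
\]
We absorb the middle term by Young's inequality. Since $\E\geq H\geq H(t+1)$ on this interval, we obtain
\[
H(t+1)\leq C_1\Phi(t)^2+\frac{C_1}{\la(t)}\big(H(t)-H(t+1)\big).
\]
Choose $C_2\geq2C_1$ so that $H\leq C_2\Phi^2$ for $t\leq1$. This is possible because $H\leq\E(u_{p_0})\leq C\Phi(p_0)^2$. Whenever $H(t)\leq C_2\Phi(t)^2$, the last inequality gives
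\[
H(t+1)\leq C_2\Phi(t)^2\,\frac{1+\la(t)/(2C_1)}{1+\la(t)/C_1}\leq C_2\Phi(t+1)^2,
\]
because $\Phi(t+1)=(1+O(\la^2))\Phi(t)$. Induction now proves \eqref{eq:H}.

Since $H$ is nonincreasing, \eqref{eq:H} gives the first inequality in \eqref{eq:mono}. By \eqref{eq:F} this implies $1/\la(t)\geq1/\la(t')-O(1)$, and hence the second.

Finally, $|du|+|\pt u|=O(\la^{-1})$ by \eqref{eq:trap}. Local elliptic or parabolic estimates at scale $\la$ then bound all space-time derivatives of order $j$ by $O(\la^{-j})$. This holds up to the boundary, by Lemma \ref{lem:approx}. If $\nu=1$, then $\int\norm{\pt u}^2=O(\la^\infty)$ on unit intervals by \eqref{eq:H}, so by interpolation $\pt u$ and all its derivatives are $O(\la^\infty)$. For both values of $\nu$ we conclude that $\E=O(\la^\infty)$. Then \eqref{eq:coerc} and interpolation on $S^3$ give $\norm{u-u_p}_{C^j}=O(\la^\infty)$. If $\nu=0$ it follows that $\pt u=\tau(u)=\tau(u_p)+O(\la^\infty)=O(\la^\infty)$ in $C^j$.
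\end{proof}

\begin{lemma}\label{lem:exist}
Let $\eps=\eps_0$ and $\nu\in\{0,1\}$. There is a smooth symmetric solution of \eqref{eq:main} on $S^3\times[0,\infty)$ with $u(0)=u_{p_0}$ that satisfies \eqref{eq:trap}, \eqref{eq:mono} and \eqref{eq:close} for all times.
\end{lemma}

\begin{proof}
For small $\la_0$, the conclusions of Lemma \ref{lem:apriori} give the inequalities in \eqref{eq:adapted} and \eqref{eq:trap} with a definite margin. Also $\si(t)\geq\si_0-t$ by \eqref{eq:pdot}. So all derivatives of the solutions in that lemma are uniformly bounded on bounded time intervals.

For $\nu=0$, the flow starting from $u_{p_0}$ is symmetric by uniqueness, and it satisfies \eqref{eq:trap} for a short time by Lemma \ref{lem:approx}. By the previous paragraph it can neither violate \eqref{eq:trap} nor become singular in finite time.

For $\nu=1$ we fix $T\geq1$ and use the Leray--Schauder fixed point index \cite[\S12]{GD}, in the following form. Let $X$ be a Banach space and let $\mathcal O\subset[0,\eps_0]\times X$ be open. Let $K\colon\mathcal O\to X$ be continuous and locally compact, and suppose that $\{(\eps,u)\in\mathcal O:K_\eps u=u\}$ is compact. Then the index of $K_\eps$ does not depend on $\eps$. It is zero if $K_\eps$ has no fixed point, and it is $\pm1$ if $K_\eps$ has exactly one fixed point and $\mathrm{id}-DK_\eps$ is injective there.

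Using the lengths of the five factors, identify a neighbourhood of $N$ in $\R^{14}$ with $N\times(\frac12,\frac32)^5$. Give it the product of $G$ with the Euclidean metric, and let $\mathcal C_\eps$ denote the Christoffel symbols in the coordinates of $\R^{14}$. We extend the definition of adapted maps to this neighbourhood by computing $\xi$ from the projection to $N$. Let $X$ be the space of symmetric $C^1$ maps $S^3\times[0,T]\to\R^{14}$, and let $\mathcal O$ be the open set of pairs $(\eps,u)$ that satisfy \eqref{eq:trap}. Define $K_\eps u$ to be the solution $\hat u$ of the linear problem
\[
\pt^2\hat u-\pt\hat u+\Delta_g\hat u=-\operatorname{tr}_{g+dt^2}\mathcal C_\eps(u)(du,du),\qquad\hat u(0)=u_{p_0},\quad\pt\hat u(T)=0.
\]
By $W^{2,q}$ estimates, $K$ is continuous and locally compact.

A fixed point is smooth. Its five radial components solve the homogeneous linear equation, with value $1$ at $t=0$ and zero Neumann data at $t=T$, so they are identically $1$. Thus a fixed point is a solution as in Lemma \ref{lem:apriori}. By the first paragraph the fixed points form a compact subset of $\mathcal O$.

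For $\eps=0$ the map $u_{p_0}$ is harmonic, and we have seen that $u\equiv u_{p_0}$ is the only fixed point. An element $Y$ of the kernel of $\mathrm{id}-DK_0$ has vanishing radial components and satisfies
\[
\pt^2Y-\pt Y-\mathcal JY=0,\qquad Y(0)=0,\quad\pt Y(T)=0,
\]
where $\mathcal J$ is the Jacobi operator of $u_{p_0}$. By \eqref{eq:energy}, \eqref{eq:hess} and \eqref{eq:Rp}, this operator is nonnegative on symmetric fields. Testing with $e^{-t}Y$ gives $\int_0^Te^{-t}(\norm{\pt Y}^2+\langle\mathcal JY,Y\rangle)\,dt=0$, so $Y=0$. The index is therefore $\pm1$, and there is a fixed point for $\eps=\eps_0$. The required solution is a subsequential limit as $T\to\infty$.
\end{proof}

We now fix $\delta$, and with it the target, by requiring that
\begin{equation}\label{eq:delta}
2C_0\,\delta\leq e^{-12\pi}.
\end{equation}
This choice does not depend on $\eta$.

\begin{proof}[Proof of Theorems \ref{thm:flow} and \ref{thm:cone}]
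Let $u$ be given by Lemma \ref{lem:exist}. We first show that $\si(t)\to-\infty$. If not, then $\si$ is bounded by \eqref{eq:mono}, and so are all derivatives of $u$. Since $\int_0^\infty\norm{\pt u}^2<\infty$, a sequence of time translates of $u$ converges smoothly to a harmonic map independent of $t$. This map is adapted by \eqref{eq:mono} and \eqref{eq:close}, contradicting Proposition \ref{prop:key}.

Next we show that $\vt(t)$ takes every value modulo $2\pi$ at arbitrarily large times. Choose a continuous lift of $\vt$ and put $\Theta=\frac1{4\la}-\vt$, so that $\Theta(0)=0$. If $\Theta$ is bounded above then $\vt\to\infty$, and the claim holds. Otherwise let $T_n$ be the first time at which $\Theta=n\pi$. Then $T_n\to\infty$. By \eqref{eq:F} we have $F\leq2\delta e^{-1/\la}$ at $T_{2n}$ and $F\geq e^{-1/\la}$ at $T_{2n+1}$. So \eqref{eq:mono} and \eqref{eq:delta} give
\begin{equation}\label{eq:ridge}
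\frac1{\la(T_{2n+1})}-\frac1{\la(T_{2n})}\geq12\pi.
\end{equation}
Hence $\vt$ increases by at least $3\pi-\pi$ on $[T_{2n},T_{2n+1}]$, and the claim holds again.

Given $\theta$, choose $t_j\to\infty$ with $\vt(t_j)=\theta$ modulo $2\pi$. By \eqref{eq:close} and Lemma \ref{lem:approx}, $u(t_j)\to v_\theta$ in $C^\infty_{loc}(S^3\setminus\Gamma)$. The energies $E(u(t))$ are bounded, so the convergence is also weak in $H^1$. For $\nu=0$ this proves Theorem \ref{thm:flow}.

For $\nu=1$ put $v(r,x)=u(x,-2\log r)$ and $r_j=e^{-t_j/2}$. Then $v$ is harmonic, and
\[
r^{-2}\int_{B_r}|dv|^2\leq C\sup_t\big(E(u(t))+\norm{\pt u(t)}^2\big)<\infty.
\]
Since $\pt u$ and its derivatives tend to zero, $u(\cdot,t_j+\cdot)\to v_\theta$ in $C^\infty_{loc}((S^3\setminus\Gamma)\times\R)$. Together with the energy bound, this is the convergence claimed in Theorem \ref{thm:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
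Define $G'$ by replacing $k(x_3,\theta)$ with $k(x_3,0)$ in \eqref{eq:G}. This replaces $F(\si,\vt)$ with $F(\si,0)$. The identity \eqref{eq:DF} is lost, but it is used only for the last assertion of Proposition \ref{prop:key}. So \eqref{eq:coerc}, \eqref{eq:grad} and Lemmas \ref{lem:apriori} and \ref{lem:exist} still hold, and we choose $\delta$ as in \eqref{eq:delta}.

Start the flow at $1/(4\la_0)=2\pi n$, with $n$ large. Then $1/(4\la(t))$ never reaches $2\pi n+\pi$. Indeed, if it did then $1/\la$ would have increased by $4\pi$, whereas the argument for \eqref{eq:ridge} requires $12\pi$. So $\si$ stays bounded, and as above the flow subconverges smoothly to an adapted harmonic map. By \eqref{eq:coerc} this map has $0<\E\leq\E(u_{p_0})\leq Ce^{-16\pi n}$. Let $n\to\infty$ and pass to a subsequence.
\end{proof}

It remains to prove the gradient inequality.

\begin{proof}[Proof of Proposition \ref{prop:key}]
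Since $|\partial_s|_g=\sech s$ and $|U_p'|=O(\la^{-1}\sech s)$, the bound \eqref{eq:adapted} gives $|\xi|=O(\la^3)$ and $|\xi'|=O(\la^2\sech s)$. The components $\xi_y,\xi_h,\xi_w$ vanish at $s=\pm\infty$, so they too are $O(\la^2\sech s)$. By \eqref{eq:sech} and Lemma \ref{lem:approx}, every profile $\tilde V$ on the segment from $U_p$ to $V$ therefore satisfies
\begin{equation}\label{eq:point}
\begin{gathered}
\sin y=O(\sech s),\qquad|\sin h|+|h'|=O(\sech(s-\si)),\\
w=O(\la),\qquad\sin y\sin h=O(\la).
\end{gathered}
\end{equation}

Consider the terms $\rho h'\sin^4h$ in $R_2$ and $\rho\sin^3h\cos h\sin w$ in $A$. Recall that $\rho$ contains the factor $\sin^2y$. So any partial derivative of these terms of order at most two, in which $y$ is differentiated at most once, contains the factor $\sin y\sin h$ and is $O(\la)$. If $y$ is not differentiated, it is $O(\la\sech s)$. This supplies the weight that $\xi_\psi$ and $\xi_\theta$ carry in $\norm\xi_*$. It follows that $A=1+O(\la)$ and $DA=O(\la)$ pointwise, and that in $L^2(\R)$
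\begin{equation}\label{eq:lin}
DR(\tilde V)\xi=L\xi+O(\la\norm\xi_*),\qquad L\xi=\big(\xi_h'-\xi_h\cos Q_\si,\ \xi_w'+\xi_w\cos Q_\si\big).
\end{equation}
Integrating along the segment and using \eqref{eq:Rp}, we get
\begin{equation}\label{eq:R}
R(V)=L\xi-(0,\Phi\beta_p)+O(\la\norm\xi_*).
\end{equation}
The third derivatives of the potential in $J$ are bounded, and those with at least two $\psi$-derivatives are $O(\sech^2s)$. So, with $d^2J$ taken at $(y_0,\psi_0)$,
\begin{equation}\label{eq:J}
\begin{aligned}
J(y,\psi)-J(y_0,\psi_0)&=\tfrac12d^2J(\xi,\xi)+O(\la\norm\xi_*^2),\\
dJ_{(y,\psi)}(\xi)&=d^2J(\xi,\xi)+O(\la\norm\xi_*^2).
\end{aligned}
\end{equation}

We now prove \eqref{eq:coerc}. The first component of $L$ is a translate of a fixed Fredholm operator $H^1(\R)\to L^2(\R)$, with kernel spanned by $\sin Q_\si$. By \eqref{eq:orth} its $L^2$ norm is at least $c\norm{\xi_h}_{H^1}$. Integration by parts shows that the second component has $L^2$ norm exactly $\norm{\xi_w}_{H^1}$, and is orthogonal to $\sin Q_\si$. On the other hand $\int\beta_p\sin Q_\si\geq1$ and $\norm{\beta_p}_{L^2}\leq C$. Pairing with $(0,\sin Q_\si)$ therefore shows that the $L^2$ norm of $L\xi-(0,\Phi\beta_p)$ controls $\Phi$. Hence it also controls $L\xi$, and it is comparable to
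\[
\Phi+\norm{\xi_h}_{H^1}+\norm{\xi_w}_{H^1}.
\]
By \eqref{eq:orth} we also have $\int\xi_\theta^2\sech^2s\leq C\int\theta'^2$. Inserting these facts, together with \eqref{eq:hess}, \eqref{eq:R} and \eqref{eq:J}, into \eqref{eq:energy} gives \eqref{eq:coerc}. The parameter $\delta$ enters only through the terms $O(\la)$, so the constants do not depend on it.

By \eqref{eq:lin} and \eqref{eq:R} we have $DR(V)\xi=R(V)+(0,\Phi\beta_p)+O(\la\norm\xi_*)$. Differentiating \eqref{eq:energy} and using \eqref{eq:J} and \eqref{eq:coerc}, we find
\begin{equation}\label{eq:dxi}
d\E(\xi)=2\E+\Phi\int_\R R_2\beta_p\,ds+O(\la\E).
\end{equation}
The middle term is at most $C\Phi\,\E^{1/2}$ in modulus, which gives \eqref{eq:grad}.

For the last assertion we cancel this term by moving along the valley. Let $\D$ act on the parameter $p$, and consider the variation
\[
Z=\D U_p=(0,\,0,\,1,\,4\la\sin Q_\si,\,\D w_p).
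\]
Its components $Z_h$, $Z_w$ and their $s$-derivatives are $O(\la\sech(s-\si))$. Apart from $\rho h'\sin^4h$, the terms of $R$ involve only $h$ and $w$. As $Z_y=0$, the remarks after \eqref{eq:point} give $D^2R(\tilde V)(\xi,Z)=O(\la\norm\xi_*)$ in $L^2$. Using \eqref{eq:Rp}, \eqref{eq:DF} and $\D\beta_p=O(\la)$, we obtain
\[
DR(V)Z=\D\big(R(U_p)\big)+O(\la\norm\xi_*)=(0,4\Phi\beta_p)+O(\la\E^{1/2}).
\]
The variation $Z$ changes neither $J$ nor $\theta'$. Hence $d\E(Z)=4\Phi\int R_2\beta_p\,ds+O(\la\E)$, and with \eqref{eq:dxi} this gives
\[
d\E\big(\xi-\tfrac14Z\big)=(2+O(\la))\,\E.
\]
If $\eps>0$ then $\E\geq c\,\Phi^2>0$, so the map is not harmonic.
\end{proof}

\end{document}
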